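\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\reals{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\td{{\sf td}}
\def\vol{{\rm Vol}}
\def\tr{{\rm tr}}
\def\aff{{\rm aff}}
\def\spn{{\rm span}}
\def\Pr{{\bf Pr}}
\def\E{{\bf E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{How to Find a Point in the Convex Hull\\ with Pure Privacy in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the task of privately producing a point in the convex hull of $n$ points taken from a grid of step $1/X$ in $[0,1]^d$. Kaplan, Sharir and Stemmer solved it with about $d^4\log X$ points, in $O(n^d)$ time under approximate differential privacy and in $n^{O(d^2)}$ time under pure differential privacy.

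We show that, under pure $\eps$-differential privacy and with failure probability $\beta$, the number of points that is necessary and sufficient is $\Theta\bigl((d^2\log(2X)+d\log(1/\beta))/\eps\bigr)$, for all $d$ and $X$. We also give an algorithm whose running time is polynomial in both $n$ and $d$. It attains this bound whenever $X\ge d^{\Omega(1)}$, and is within a factor $O(\log d)$ of it on coarser grids. Its output has Tukey depth close to $n/(2(d+1))$. The algorithm rests on two constructions. One is a relaxation of Tukey depth that has constant sensitivity and is computable by linear programming. The other is a rejection sampler that selects, with pure privacy, a subspace that the input spans many times over.
\end{abstract}

\section{Introduction}

An algorithm that summarizes personal records can expose those records, even if its output looks like a harmless aggregate. Differential privacy rules this out by bounding the effect of each record on the distribution of the output.

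\begin{definition}[Dwork et al.~\cite{DMNS}]
Two multisets are \emph{neighbors} if one is obtained from the other by replacing one element. A randomized algorithm $\mathcal A$ is \emph{$(\eps,\delta)$-differentially private} if $\Pr[\mathcal A(S)\in T]\le e^\eps\Pr[\mathcal A(S')\in T]+\delta$ for all neighbors $S,S'$ and all events $T$. The case $\delta=0$ is called \emph{pure}, and we then say that $\mathcal A$ is \emph{$\eps$-private}. The case $\delta>0$ is called \emph{approximate}.
\end{definition}

When the records are points, a minimal requirement of a summary point is that it lie in their convex hull. This cannot be guaranteed privately for arbitrary real inputs, even on a line~\cite{BNSV}, so the input is restricted to a grid.

\medskip
\noindent\fbox{\parbox{0.96\textwidth}{
{\bf The private interior point problem.} Let $G=\{0,1/X,\ldots,1\}^d$. Design a private algorithm that, for every multiset $S$ of $n$ points of $G$, returns a point of the convex hull of $S$ with probability at least $1-\beta$. The returned point need not belong to $G$.
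}}
\medskip

The least $n$ for which this is possible is the \emph{sample complexity}. We determine it for pure privacy, and study the running time needed to attain it.

\subsection{Previous Work}

Beimel et al.~\cite{BMNS} solved the problem by privately maximizing Tukey depth. Suppressing the privacy and confidence parameters, they need $O(d^4\log X)$ points under pure privacy, and about $d^{2.5}8^{\log^*|G|}$ points under approximate privacy. Both algorithms take time exponential in $d$ and in $\log X$.

Kaplan, Sharir and Stemmer~\cite{KSS} removed the exponential dependence on $\log X$. Their main theorem gives an $(\eps,\delta)$-private algorithm that uses $O(d^4\log(dX/\delta)/\eps)$ points, runs in $O(n^d)$ time, and returns a point of depth $n/(4d)$ with probability $1-\delta$. They also give a purely private algorithm with a similar sample size and running time $n^{O(d^2)}$. They asked for an algorithm that is polynomial in $n$ and $d$.

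Kaplan et al.~\cite{KMMST} answered this question for approximate privacy, by a reduction to private linear programming. The exponent of $d$ in their sample size is $17$. Their linear programming subroutine has since been improved, again under approximate privacy~\cite{ENNV}. With no restriction on time, approximate privacy allows a sample size polynomial in $d$ and $\log^*X$~\cite{NTY}.

For pure privacy, the best upper bound we know of, with any running time, is still $O(d^4\log X)$. The recent general framework of Afzali, Ashtiani and Smith~\cite{AAS} gives $O(d^3\log|G|)$, which is the same bound. The standard packing argument~\cite{BKN,HT} gives the lower bound $\Omega(d\log X)$.

Without privacy, points of depth close to $n/d$ are computed in polynomial time by Cherapanamjeri~\cite{Cher}, who achieves depth $\Omega(n/d)$ up to a small perturbation, and by Dutta and Pisula~\cite{DP}, who lose logarithmic factors.

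\subsection{Our Construction}

\begin{theorem}\label{thm:main}
For every fixed $\gamma\in(0,1)$ there is a constant $C$ for which the following holds, for all integers $d,X\ge1$, all $\eps\in(0,1]$ and all $\beta\in(0,1/10]$.
\begin{enumerate}
\item[(a)] If $n\ge \frac C\eps\bigl(d^2\log(2dX)+d\log\frac1\beta\bigr)$, then there is an $\eps$-private algorithm that runs in $n^{O(1)}$ time and, with probability at least $1-\beta$, returns a point of Tukey depth at least $(1-\gamma)\frac{n}{2(d+1)}$. The exponent in the running time is an absolute constant.
\item[(b)] If $n\ge \frac C\eps\bigl(d^2\log(2X)+d\log\frac1\beta\bigr)$, then the same holds without the bound on the running time.
\item[(c)] Every $\eps$-private algorithm that returns a point of the convex hull (or just of the affine hull) with probability at least $1-\beta$ requires $n=\Omega\bigl(\frac1\eps\bigl(d^2\log(2X)+d\log\frac1\beta\bigr)\bigr)$.
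\end{enumerate}
\end{theorem}

For $d\ge2$ and $\gamma=1/4$ the depth is at least $n/(4d)$. Taking $\beta=\delta$, part (a) therefore improves the main theorem of~\cite{KSS} in three ways. The privacy is pure, the time is polynomial, and $d^4$ is replaced by $d^2$. As in~\cite{KSS}, we measure time in the real RAM model.

We keep the outline of~\cite{KSS}: first find a subspace in which the input is not degenerate, and then run the exponential mechanism with respect to volume in that subspace. Both steps are carried out differently.

\medskip\noindent{\bf The full-dimensional case.}
We certify that a point is deep by writing it as a positive combination of the input in which no term dominates in any direction. Such certificates are the solutions of a linear program, and they can be repaired when an input point is deleted. The certified region has volume $(dX)^{-O(d)}$, in place of the bound $(dX)^{-d^3}$ used in~\cite{KSS}. To prove this we use a variant of radial isotropic position~\cite{Barthe,Forster}, a tool that was applied to centerpoints in~\cite{Cher}. Running the exponential mechanism on a convex relaxation is an approach known from private mean estimation~\cite{HKM}.

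\medskip\noindent{\bf Handling degeneracies.}
We select the subspace in one step, without recursion, using the score $|S\cap F|-m\dim F$ for a suitable $m$. Pure privacy forces us to give positive probability to every subspace spanned by grid points, including those unrelated to the input. We generate subspaces from a basis of the input and a few random grid points, and correct the distribution by rejection. The bases come from a fractional packing, in the spirit of Karger's use of tree packings for minimum cuts~\cite{Karger}.

\medskip
Sections~\ref{sec:base}--\ref{sec:poly} prove part (a), Section~\ref{sec:coarse} proves part (b), and Section~\ref{sec:lower} proves part (c).

\section{Preliminaries}

Put $D=d+1$, $N=|G|=(X+1)^d$, $\kappa=\ln(2N^2)$ and $L=\ln(2DX^2)$. Note that $D\le\kappa$.

For the upper bounds it suffices to obtain privacy $O(\eps)$, failure probability $O(\beta)$ and depth $(1-O(\gamma))n/(2D)$, with absolute constants, and then rescale. We may thus assume that $\gamma\le1/10$ and that $1/\eps$ is an integer. Other constants may depend on $\gamma$. In Sections~\ref{sec:base}--\ref{sec:coarse} we assume that
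\begin{equation}\label{eq:n}
n\ge \frac{CD}{\eps}\Bigl(\kappa+\ln\frac1\beta\Bigr)
\end{equation}
for a sufficiently large $C$. In particular $d$, $\log X$, $1/\eps$ and $\log(1/\beta)$ are at most $n$. We set
\[
\lambda=\lceil(1-2\gamma)n/D\rceil,\qquad\text{so that}\qquad \lambda D\le n\le 2\lambda D .
\]
All parameters are computed from the public value $n$. Copies of a point in a multiset count as distinct elements.

\subsection{The exponential mechanism}

The mechanisms below follow McSherry and Talwar~\cite{MT}: they assign weights to outputs and sample in proportion to weight. If inserting an element multiplies each weight by a factor in $[e^{-a},e^{a'}]$, then it changes each probability by a factor of at most $e^{a+a'}$. A replacement is a deletion followed by an insertion, so such a mechanism is $2(a+a')$-private. We also use the standard facts that privacy parameters add under composition and are preserved by post-processing.

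\subsection{Tukey depth}

The Tukey depth of a point is the least number of input points in a closed halfspace that contains it. A point of positive depth lies in the convex hull.

We work in homogeneous coordinates, replacing $x\in G$ by the integer vector $(1,Xx)$. Let $\Gamma_k=\{1\}\times\{0,\ldots,X\}^{k-1}$, so the input is a multiset over $\Gamma_D$. For a multiset $V$ over $\Gamma_k$ and a vector $z\in\reals^k$ with positive first coordinate, the depth of the point represented by $z$ is
\[
\td_V(z)=\min_{\theta\perp z}\bigl|\{v\in V:\ip\theta v\ge0\}\bigr| .
\]
We call $V$ \emph{rich} if $|V|\le n$ and $V$ contains $\lambda$ disjoint bases of $\reals^k$.

\subsection{Packing bases}

For a multiset $U$ of vectors, let $r(U)$ be its rank. We use two classical results on matroids.

\begin{theorem}[Edmonds~\cite{Edmonds}]\label{thm:edmonds}
A multiset $V$ in a $k$-dimensional vector space contains $\lambda$ disjoint bases of that space if and only if $|V\setminus U|\ge\lambda(k-r(U))$ for all $U\subseteq V$.
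\end{theorem}

\begin{theorem}[Fujishige~\cite{Fuj}; see~\cite{GLS} for the algorithmic tools]\label{thm:fuj}
Let $S$ be a nonempty multiset of nonzero rational vectors. Let $x$ be the point of least norm in the convex hull of the incidence vectors of the maximal independent subsets of $S$. Then every set $U=\{e\in S:x_e<t\}$ satisfies $\sum_{e\in U}x_e=r(U)$. The point $x$, and a representation of it as a convex combination of at most $|S|+1$ such incidence vectors, can be computed in polynomial time.
\end{theorem}

\section{The full-dimensional case}\label{sec:base}

In this section $1\le k\le D$, and $V=(v_j)$ is a multiset over $\Gamma_k$ with $|V|\le n$. Our mechanism is private for all such $V$, and is accurate when $V$ is rich.

\paragraph*{A computable depth.}
We call nonnegative coefficients $c=(c_j)$ \emph{$t$-balanced} if
\begin{equation}\label{eq:bal}
t\max_j|\ip\theta{c_jv_j}|\le\sum_j|\ip\theta{c_jv_j}|\qquad\text{for all }\theta\in\reals^k .
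\end{equation}
The right side is the support function of the zonotope $\sum_j[-c_jv_j,c_jv_j]$. Hence \eqref{eq:bal} holds if and only if there are numbers $s_{ij}$ with
\begin{equation}\label{eq:lp}
t\,c_iv_i=\sum_j s_{ij}v_j,\qquad -c_j\le s_{ij}\le c_j\qquad\text{for all }i,j .
\end{equation}
Let $K_t(V)$ be the set of sums $\sum_jc_jv_j$ over all $t$-balanced $c$. These sets shrink as $t$ grows. Since \eqref{eq:lp} is linear in $(c,s)$, they are convex cones. Define the \emph{score} $q_V(z)$ as the largest $t\in\{1,\ldots,n\}$ with $z\in K_t(V)$, or as $0$ if there is none.

\begin{lemma}\label{lem:score}
(i) If $z\in K_t(V)$ is nonzero then $\td_V(z)\ge t/2$.

\noindent (ii) If $V^+$ is obtained from $V$ by inserting one element, then $q_V\le q_{V^+}\le q_V+3$.
\end{lemma}
\begin{proof}
(i) Write $z=\sum_jc_jv_j$ with $c$ $t$-balanced, and let $\theta\perp z$. The numbers $\ip\theta{c_jv_j}$ sum to zero. Let $M$ be their largest absolute value. If $M>0$, then the positive ones sum to at least $tM/2$ by \eqref{eq:bal}, so there are at least $t/2$ of them. If $M=0$, then $\ip\theta{v_j}=0$ whenever $c_j>0$. There are at least $t$ such indices, by \eqref{eq:bal} applied to the first coordinate vector.

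(ii) For the first inequality, give the new element the coefficient $0$. For the second, let $z=\sum_ja_j$, where $a_j=c_jv_j$ and $c$ is $t$-balanced on $V^+$ with $t\ge4$. Let the new element have index $0$. By \eqref{eq:lp} we can write $a_0=\sum_{j\ne0}\sigma_ja_j$ with $|\sigma_j|\le1/(t-1)$. Then $z=\sum_{j\ne0}a'_j$, where $a'_j=(1+\sigma_j)a_j$. For any $\theta$, with $M=\max_j|\ip\theta{a_j}|$, we have
\[
\sum_{j\ne0}|\ip\theta{a'_j}|\ge\frac{t-2}{t-1}\,(t-1)M,\qquad
\max_{j\ne0}|\ip\theta{a'_j}|\le\frac{t}{t-1}M .
\]
Since $(t-2)(t-1)/t\ge t-3$, we get $z\in K_{t-3}(V)$.
\end{proof}

\paragraph*{The sampling mechanism.}
Let $Q=[0,2DX]^k$. We draw $z\in Q$ with density proportional to $e^{\eps q_V(z)}$. By Lemma~\ref{lem:score}(ii), this is $O(\eps)$-private.

\paragraph*{Utility.}
We exhibit a large set of points of high score. This construction is used only in the analysis of the present mechanism. Put
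\[
t_0=(1-2\gamma)\lambda,\qquad t_1=\lfloor(1-3\gamma)\lambda\rfloor,\qquad t_2=\lfloor(1-4\gamma)\lambda\rfloor .
\]
Let $\varphi(y)=y-\gamma\ln(1+y)$. (The logarithmic term is needed only in Section~\ref{sec:coarse}.) For a rich $V$ and $y\in[0,\infty)^V$, define
\[
A(y)=\frac1\lambda\sum_je^{-y_j}v_jv_j^T,\qquad \Psi(y)=t_0\ln\det A(y)+\sum_j\varphi(y_j).
\]

\begin{lemma}\label{lem:weights}
The function $\Psi$ has a minimizer $y$. Put $A=A(y)$, $a_j=e^{-y_j/2}v_j$ and $\tau_j=a_j^T(\lambda A)^{-1}a_j$. Then
\begin{enumerate}
\item[(i)] $\sum_jy_j\le\lambda DL/\gamma$ and $\ln\det A\ge-DL/\gamma$;
\item[(ii)] $t_0\tau_j\le\varphi'(y_j)\le1$ for all $j$, and $t_0\tau_j=\varphi'(y_j)$ if $y_j>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A basis $B$ of integer vectors has determinant at least $1$ in absolute value, so $\ln\det\sum_{j\in B}e^{-y_j}v_jv_j^T\ge-\sum_{j\in B}y_j$. Apply this to the $\lambda$ disjoint bases. Since $\ln\det$ is concave and monotone, we get $\ln\det A(y)\ge-\frac1\lambda\sum_jy_j$.

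As $\varphi(y)\ge(1-\gamma)y$, it follows that $\Psi(y)\ge\gamma\sum_jy_j$. In particular a minimizer exists. The diagonal entries of $A(0)$ are at most $nX^2/\lambda\le2DX^2$, so $\Psi(0)\le\lambda DL$ by Hadamard's inequality. This proves (i). Part (ii) is the first-order optimality condition, because $\partial\Psi/\partial y_j=\varphi'(y_j)-t_0\tau_j$.
\end{proof}

For each rich $V$ we fix a minimizer, and define the \emph{core} of $V$ to be the zonotope
\[
P(V)=\Bigl\{\frac1\lambda\sum_js_ja_j:\ 1-\gamma\le s_j\le1\Bigr\}.
\]

\begin{lemma}\label{lem:core}
We have $P(V)\subseteq K_{t_1}(V)\cap Q$ and $\vol(P(V))\ge(\gamma/2)^k\sqrt{\det A}$. Every $z\in P(V)$ satisfies $z^TA^{-1}z\le2D$.
\end{lemma}
\begin{proof}
Put $\Sigma=\lambda A=\sum_ja_ja_j^T$. Fix $\theta$ and let $M=\max_j|\ip\theta{a_j}|$. By Cauchy--Schwarz, $\ip\theta{a_j}^2\le\tau_j\,\theta^T\Sigma\theta$. Hence
\[
t_0M^2\le\sum_j\ip\theta{a_j}^2\le M\sum_j|\ip\theta{a_j}| .
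\]
So the coefficients $e^{-y_j/2}$ are $t_0$-balanced. After multiplication by the $s_j/\lambda$ they are $(1-\gamma)t_0$-balanced, and $(1-\gamma)t_0\ge t_1$. The coordinates of a point of $P(V)$ lie in $[0,nX/\lambda]$, so $P(V)\subseteq Q$.

For a $k$-element index set $B$, let $a_B$ be the matrix with columns $a_j$, $j\in B$. The volume formula for zonotopes gives $\vol(P(V))=(\gamma/\lambda)^k\sum_B|\det a_B|$. Hadamard's inequality for the vectors $\Sigma^{-1/2}a_j$ gives $|\det a_B|\le t_0^{-k/2}\sqrt{\det\Sigma}$. The Cauchy--Binet formula gives $\sum_B(\det a_B)^2=\det\Sigma$. Together,
\[
\sum_B|\det a_B|\ge t_0^{k/2}\sqrt{\det\Sigma}=(t_0\lambda)^{k/2}\sqrt{\det A},
\]
and the volume bound follows.

Finally, the matrix $(a_i^T\Sigma^{-1}a_j)_{i,j}$ is an orthogonal projection, so $z^TA^{-1}z\le\frac1\lambda\sum_js_j^2\le2D$.
\end{proof}

\begin{theorem}\label{thm:base}
Suppose that $V$ is rich and $n\ge\frac{CD}\eps(DL+\ln\frac1\beta)$. Then the mechanism returns a point of $K_{t_2}(V)$ with probability at least $1-\beta$.
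\end{theorem}
\begin{proof}
Compare the points of score below $t_2$ with the core. By Lemmas~\ref{lem:weights} and~\ref{lem:core}, the failure probability is at most
\[
\frac{e^{\eps(t_2-1)}\vol(Q)}{e^{\eps t_1}\vol(P(V))}\le\exp\bigl(-\eps\gamma\lambda+O(DL)\bigr)\le\beta .\qedhere
\]
\end{proof}

\section{Handling degeneracies}\label{sec:deg}

A \emph{flat} is a linear subspace of $\reals^D$ spanned by elements of $\Gamma_D$. This includes $\{0\}$ and $\reals^D$. Our goal is to select a nonzero flat $F$ such that $S\cap F$ contains $\lambda$ disjoint bases of $F$.

Given such a flat, of dimension $k$, we reduce to Section~\ref{sec:base} by a projection, as in~\cite{KSS}. Take the lexicographically first set of $k$ coordinates on which the projection of $F$ is injective. This set contains the first coordinate. The image $V$ of $S\cap F$ is then a rich multiset over $\Gamma_k$. If $z\in\reals^k$ has positive first coordinate, its preimage in $F$ has depth at least $\td_V(z)$ with respect to $S$. For a fixed $F$, replacing an element of $S$ changes $V$ by at most one deletion and one insertion.

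\subsection{Finding a well-spanned flat privately}

If $N\le1/\eps$, we \emph{pad} the input by adding one copy of each element of $\Gamma_D$. This adds at most $1/\eps$ elements and is used only for selecting the flat. Below, $S$ is the input after this step. For real $m$ let
\[
f_S(m,F)=|S\cap F|-m\dim F,\qquad M_S(m)=\max_Ff_S(m,F).
\]

Let $x=\sum_{i=1}^\nu p_i\mathbf 1_{B_i}$, with all $p_i>0$, be given by Theorem~\ref{thm:fuj}. Each $x_e$ is positive, since otherwise the set $\{e:x_e=0\}$ would be nonempty and of rank zero. Put $\ell_e=1/x_e$. For every $U\subseteq S$,
\begin{equation}\label{eq:avg}
|U|=\sum_ip_i\sum_{e\in B_i\cap U}\ell_e .
\end{equation}

\begin{lemma}\label{lem:mu}
The multiset $\{\ell_e:e\in B_i\}$ is the same for all $i$. Pad it with zeros to $\mu_1,\ldots,\mu_D$. Then $M_S(m)=\sum_{j=1}^D(\mu_j-m)_+$ for every real $m$.
\end{lemma}
\begin{proof}
For $m\ge0$ let $U_m=\{e:\ell_e>m\}$. Each $|B_i\cap U_m|$ is at most $r(U_m)$, and their weighted average equals $r(U_m)$ by Theorem~\ref{thm:fuj}. So all of them equal $r(U_m)$, which proves the first claim.

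For $m\ge0$, equation \eqref{eq:avg} and the bound $\dim F\ge|B_i\cap F|$ give $f_S(m,F)\le\sum_j(\mu_j-m)_+$. The flat $\spn(U_m)$ attains this value. For $m<0$ the best flat is $\reals^D$, and $\sum_j\mu_j=|S|$ by \eqref{eq:avg}.
\end{proof}

We choose $m$ together with $F$, from the set
\[
I=\{m_0+j/\eps:1\le j\le D\},\qquad m_0=\lceil(1-\gamma)n/D\rceil .
\]
The weight $e^{\eps f_S(m,F)}$ is modified by two factors. The first is the normalizer
\[
W_S(m)=\prod_{j=1}^D\bigl(1+e^{\eps(\mu_j-m)}\bigr)\ge e^{\eps M_S(m)} .
\]

The second accounts for flats that the input does not span. Let $\eta=1/(2N)$ and $b=\lceil\kappa/\eps\rceil$, so $e^{-\eps b}\le\eta/N$. By \eqref{eq:n}, every $m\in I$ is at least $2b$. For a finite sequence $R$ of elements of $\Gamma_D\cap F$, define its \emph{defect}
\[
\Delta_S(F,R)=\max_{U\subseteq S\cap F}\Bigl\{b\bigl(\dim F-r(U\cup R)\bigr)-|(S\cap F)\setminus U|\Bigr\}.
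\]
Taking $U=S\cap F$ shows that the defect is nonnegative. Call $R$ \emph{admissible} for $F$ if $R$ and $S\cap F$ together span $F$.

The mechanism draws a triple $(m,F,R)$, with $m\in I$ and $R$ admissible for $F$, in proportion to
\[
w_S(m,F,R)=\frac{e^{\eps f_S(m,F)}}{W_S(m)}\;\eta^{|R|}e^{-\eps\Delta_S(F,R)} ,
\]
and releases only $F$. We write $h_S(F)=\sum_R\eta^{|R|}e^{-\eps\Delta_S(F,R)}$, where the sum is over the admissible sequences. Note that $h_S(F)\le\sum_{j\ge0}(N\eta)^j=2$.

\subsubsection{Privacy analysis}

Let $S^+$ be obtained from $S$ by inserting an element $u$.

\begin{lemma}\label{lem:W}
$W_S(m)\le W_{S^+}(m)\le e^\eps W_S(m)$.
\end{lemma}
\begin{proof}
Let $\xi$ have the distribution function $1/(1+e^{-t})$. Then $\E(t-\xi)_+=\ln(1+e^t)$. By Lemma~\ref{lem:mu}, $\ln W_S(m)=\eps\,\E M_S(m+\xi/\eps)$. The claim follows from $M_S\le M_{S^+}\le M_S+1$.
\end{proof}

An insertion can create new admissible sequences. The defect is designed so that their weight is covered by sequences that were already admissible.

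\begin{lemma}\label{lem:h}
$h_S(F)\le h_{S^+}(F)\le e^{2\eps}h_S(F)$.
\end{lemma}
\begin{proof}
We may assume $u\in F$. Compare a set $U\subseteq S\cap F$ with its two counterparts $U$ and $U\cup\{u\}$ in $S^+\cap F$. This shows that, for every $R$,
\[
\Delta_S(F,R)-1\le\Delta_{S^+}(F,R)\le\Delta_S(F,R).
\]
A sequence admissible under $S$ remains admissible under $S^+$. This gives the first inequality, and shows that these sequences contribute at most $e^\eps h_S(F)$ to $h_{S^+}(F)$.

Now let $R$ be admissible under $S^+$ but not under $S$. Then $u$ is outside the span of $R\cup(S\cap F)$. In particular $S$ has no copy of $u$, so the input was not padded and $1/N<\eps$. Let $R'$ be $R$ with $u$ appended. It is admissible under $S$. Moreover $r(U\cup R')=r(U\cup R)+1$ for all $U\subseteq S\cap F$, so $\Delta_S(F,R')=\Delta_S(F,R)-b$. Therefore
\[
\eta^{|R|}e^{-\eps\Delta_{S^+}(F,R)}\le\frac{e^\eps e^{-\eps b}}{\eta}\;\eta^{|R'|}e^{-\eps\Delta_S(F,R')}\le\eps e^\eps\,\eta^{|R'|}e^{-\eps\Delta_S(F,R')} .
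\]
The map $R\mapsto R'$ is injective, so the new sequences contribute at most $\eps e^\eps h_S(F)$. Finally, $e^\eps(1+\eps)\le e^{2\eps}$.
\end{proof}

The total weight of a pair $(m,F)$ is $e^{\eps f_S(m,F)}h_S(F)/W_S(m)$. By the two lemmas, an insertion multiplies it by a factor in $[e^{-\eps},e^{3\eps}]$. Hence the selection of $F$ is $8\eps$-private.

\subsubsection{Utility analysis}

The next lemma is the reason for letting $m$ vary: most values in $I$ are close to only a few of the $\mu_j$.

\begin{lemma}\label{lem:total}
The total weight of all triples is at least $De^{-4}$.
\end{lemma}
\begin{proof}
Fix $m\in I$ and let $F$ maximize $f_S(m,\cdot)$. Comparing $F$ with $\spn(U)$ gives $|(S\cap F)\setminus U|\ge m(\dim F-r(U))$ for all $U\subseteq S\cap F$. Since $m\ge b$, the empty sequence is admissible and has defect zero. The resulting triple has weight
\[
\frac{e^{\eps M_S(m)}}{W_S(m)}=\prod_j\frac1{1+e^{-\eps|\mu_j-m|}}\ge\exp\Bigl(-\sum_je^{-\eps|\mu_j-m|}\Bigr).
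\]
For each $j$ we have $\sum_{m\in I}e^{-\eps|\mu_j-m|}\le2/(1-e^{-1})<4$. So the exponent averages at least $-4$ over the $D$ values of $m$, and Jensen's inequality completes the proof.
\end{proof}

\begin{theorem}\label{thm:flat}
The selection is $8\eps$-private. With probability at least $1-\beta$ the selected flat $F$ is nonzero and the original input contains $\lambda$ disjoint bases of $F$.
\end{theorem}
\begin{proof}
It remains to prove the second statement. Fix $m\in I$. By \eqref{eq:avg} and convexity,
\[
\sum_Fe^{\eps f_S(m,F)/2}\le\sum_ip_i\sum_F\exp\Bigl(\frac\eps2\Bigl(\sum_{e\in B_i\cap F}\ell_e-m\dim F\Bigr)\Bigr).
\]
For $J\subseteq B_i$, at most $N^j$ flats satisfy $B_i\cap F=J$ and $\dim F=|J|+j$. As $e^{-\eps m/2}\le\eta$, the sum over $F$ on the right is at most
\[
2\sum_{J\subseteq B_i}\exp\Bigl(\frac\eps2\sum_{e\in J}(\ell_e-m)\Bigr)\le2^{D+1}e^{\eps M_S(m)/2}.
\]
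Let $a=\gamma n/(2D)$. Using $h_S\le2$ and $W_S(m)\ge e^{\eps M_S(m)}$, we see that the triples with $f_S(m,F)\le M_S(m)-a$ have total weight at most $D\,2^{D+2}e^{-\eps a/2}$. By Lemma~\ref{lem:total} and \eqref{eq:n}, their probability is at most $\beta$.

Suppose then that $f_S(m,F)>M_S(m)-a$. We have $M_S(m)\ge n-mD\ge\gamma n-D-D^2/\eps>a$, so $F\ne\{0\}$. Let $V_0$ be the part of the original input that lies in $F$, and let $U\subseteq V_0$ satisfy $r(U)<\dim F$. Comparing $F$ with $\spn(U)$, and allowing for the padding, we get
\[
|V_0\setminus U|\ge m(\dim F-r(U))-a-1/\eps\ge(m_0-a)(\dim F-r(U)).
\]
Since $m_0-a\ge\lambda$, Theorem~\ref{thm:edmonds} applies.
\end{proof}

\section{A polynomial-time algorithm via rejection sampling}\label{sec:poly}

Our \emph{ideal algorithm} selects $F$, samples $z$ as in Section~\ref{sec:base}, and returns the point represented by the preimage of $z$ in $F$. If $F=\{0\}$ it returns a fixed point. It is $O(\eps)$-private. Under the hypothesis of Theorem~\ref{thm:main}(a), Theorems~\ref{thm:base} and~\ref{thm:flat} and Lemma~\ref{lem:score}(i) show that its output has depth at least $t_2/2=(1-O(\gamma))n/(2D)$ with probability at least $1-2\beta$. We now implement it.

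\subsection{Sampling the flat}

We compute the sets $B_i$ and the numbers $\ell_e$, and repeat the following round until it accepts.
\begin{enumerate}
\item Choose $m\in I$ and $i\in\{1,\ldots,\nu\}$ uniformly. Form $J\subseteq B_i$ by including each $e$ independently, with probability $e^{\eps(\ell_e-m)}/(1+e^{\eps(\ell_e-m)})$.
\item Draw two independent sequences $R$ and $R^*$. Each has length $j\ge0$ with probability $2^{-j-1}$, and has independent uniform entries in $\Gamma_D$. Set $F=\spn(J\cup R^*\cup R)$.
\item Reject unless all of the following hold: $i$ is the first index that maximizes $\sum_{e\in B_i\cap F}\ell_e$; $J=B_i\cap F$; and $R^*$ is the sequence obtained by greedily extending $J$ to a basis of $\spn(S\cap F)$, scanning $S\cap F$ in a fixed order.
\item Accept $(m,F,R)$ with probability $w_S(m,F,R)/(4D\nu\pi)$, where
\[
\pi=\frac1{4D\nu}\cdot\frac{\exp\bigl(\eps\sum_{e\in J}(\ell_e-m)\bigr)}{\prod_{e\in B_i}(1+e^{\eps(\ell_e-m)})}\cdot\eta^{|R^*|+|R|}.
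\]
\end{enumerate}

\begin{lemma}\label{lem:reject}
Each round accepts with probability $\Omega(1/n)$, and the accepted triple is distributed in proportion to $w_S$. A round takes time polynomial in $n$ and the lengths of its two sequences.
\end{lemma}
\begin{proof}
If step 3 is passed then $J\cup R^*$ spans $\spn(S\cap F)$, so $R$ is admissible. Conversely, each triple with $R$ admissible arises from exactly one outcome of steps 1--2 that passes step 3. That outcome has probability $\pi$.

By \eqref{eq:avg} and the choice of $i$, we have $|S\cap F|\le\sum_{e\in J}\ell_e$. Also $\dim F\ge|J|+|R^*|$ and $e^{-\eps m}\le\eta$. Hence
\[
e^{\eps f_S(m,F)}\le\exp\Bigl(\eps\sum_{e\in J}(\ell_e-m)\Bigr)\,\eta^{|R^*|}.
\]
The product in the denominator of $\pi$ is at most $W_S(m)$, and the defect is nonnegative. So $w_S\le4D\nu\pi$, and step 4 is well defined.

Each triple is therefore accepted with probability exactly $w_S/(4D\nu)$. By Lemma~\ref{lem:total} these probabilities sum to at least $e^{-4}/(4\nu)=\Omega(1/n)$. The defect is computed by minimizing the submodular function $U\mapsto b\,r(U\cup R)+|(S\cap F)\setminus U|$, which takes polynomial time~\cite{GLS}. The remaining steps are linear algebra.
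\end{proof}

By bounding the number of rounds and the lengths of the sequences, we obtain a sampler with total variation error $\zeta$ and worst-case running time polynomial in $n$ and $\log(1/\zeta)$.

\subsection{Implementing the exponential mechanism}

We use the following consequence of known algorithms for convex bodies.

\begin{theorem}[Lov\'asz and Vempala~\cite{LV}; Cousins and Vempala~\cite{CV}]\label{thm:vol}
Let a convex body in $\reals^k$ be given by a membership oracle, a ball of radius $r_1$ inside it, and a ball of radius $r_2$ containing it. In time polynomial in $k$, $\log(r_2/r_1)$, $1/\eps$ and $\log(1/\zeta)$, one can estimate its volume within a factor $e^{\pm\eps}$ with failure probability $\zeta$, and one can sample a point whose distribution is within total variation distance $\zeta$ of uniform.
\end{theorem}

\paragraph*{Sampling from the layers.}
Put $C_0=Q$, and $C_t=K_t(V)\cap Q$ for $1\le t\le n$. Put $\omega_0=1$ and $\omega_t=e^{\eps t}-e^{\eps(t-1)}$. Then $e^{\eps q_V}=\sum_t\omega_t\mathbf 1_{C_t}$ on $Q$. As in~\cite{KSS}, it suffices to choose $t$ in proportion to $\omega_t\vol(C_t)$ and then sample uniformly from $C_t$.

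By \eqref{eq:lp}, $C_t$ is the projection of a rational polytope whose description has $n^{O(1)}$ bits. Linear programming thus provides a membership oracle. It also either shows that $C_t$ has volume zero, or finds $k+1$ affinely independent points of $C_t$ with $n^{O(1)}$ bits each~\cite{GLS}. In the latter case their simplex contains a ball of radius $2^{-n^{O(1)}}$, and Theorem~\ref{thm:vol} applies. Using estimated volumes in place of the true ones changes the density by a factor of at most $e^{\pm2\eps}$, provided that all the estimates succeed.

\paragraph*{Rounding.}
Subdivide $Q$ into cubes of side $2^{-\sigma}$, and replace $z$ by the center of its cube. Suppose $z\in C_{t_2}$ but the center is not in $C_{t_2}$. Then $z$ is within distance $\sqrt k\,2^{-\sigma}$ of the boundary of $C_{t_2}$. The surface area of a convex subset of $Q$ is at most that of $Q$, so such points have volume at most $k^{3/2}2^{-\sigma}\vol(Q)$. The ideal density is at most $e^{\eps n}/\vol(Q)$. Hence, for a suitable $\sigma=O(n)$, rounding adds at most $\beta$ to the failure probability.

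The output of the rounded ideal algorithm is determined by the reduced row echelon basis of $F$ and the index of the cube. We encode these as a string of a fixed length $\Lambda=n^{O(1)}$. Strings that are not valid encodings are decoded to a fixed point.

\paragraph*{Restoring pure privacy.}
The sampling errors are absorbed by mixing with the uniform distribution, a standard device (see~\cite{BV}). Let $p$ be the distribution of the ideal string and $\tilde p$ that of the implemented one. By the above, $\tilde p$ is within total variation distance $O(n\zeta)$ of a distribution $p'$ with $e^{-2\eps}p\le p'\le e^{2\eps}p$. Choose $\zeta$ so that this distance is at most $\eps\beta2^{-\Lambda}/2$. Then $\log(1/\zeta)=n^{O(1)}$.

The final algorithm uses a uniformly random string with probability $\beta$, and the implemented string otherwise. The probability of each string $o$ is then within a factor $1\pm\eps/2$ of $(1-\beta)p'(o)+\beta2^{-\Lambda}$. So the algorithm is $O(\eps)$-private. It fails with probability $O(\beta)$ and runs in $n^{O(1)}$ time. This proves Theorem~\ref{thm:main}(a). \qed

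\section{Coarse grids}\label{sec:coarse}

If $X\ge d$ then part (b) of Theorem~\ref{thm:main} follows from part (a). We now assume $X<d$, so that $L^2=O(D)$. Theorem~\ref{thm:flat} needs only \eqref{eq:n}, so it is enough to replace the mechanism of Section~\ref{sec:base}.

\paragraph*{The sampling mechanism.}
For a rich multiset $V'$ over $\Gamma_k$, let $\rho_{V'}$ be the uniform density on its core. On input $V$ we sample $z$ with density proportional to
\[
g_V(z)=\max_{V'\text{ rich}}e^{-\eps|V\triangle V'|}\rho_{V'}(z).
\]
This is a form of the inverse sensitivity mechanism~\cite{AD}. The maximum is over a finite nonempty set. An insertion changes $g_V$ by a factor of at most $e^{\pm\eps}$, so the mechanism is $O(\eps)$-private.

\paragraph*{Utility.}
We show that one density covers all the cores, with a loss that grows slowly with the distance from $V$. The first step is the stability of the minimizer in Lemma~\ref{lem:weights}. Primed symbols refer to $V'$.

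\begin{lemma}\label{lem:stable}
If $V$ and $V'$ are rich, then
$\displaystyle\sum_{j\in V\cap V'}\frac{|y_j-y'_j|}{(1+y_j)(1+y'_j)}\le\frac{|V\triangle V'|}\gamma$.
\end{lemma}
\begin{proof}
Let $U=\{j\in V\cap V':y'_j<y_j\}$ and $U'=U\cup(V'\setminus V)$. Split $A=A_1+A_2$, where $A_1$ consists of the terms indexed by $U$. Split $A'=A'_1+A'_2$ in the same way using $U'$. Then $A_1\preceq A'_1$ and $A'_2\preceq A_2$. The quantity
\[
\sum_{j\in U}\tau_j=\tr\bigl(A_1(A_1+A_2)^{-1}\bigr)=k-\tr\bigl(A_2(A_1+A_2)^{-1}\bigr)
\]
is increasing in $A_1$, by the last form, and decreasing in $A_2$, by the middle form. Hence $\sum_U\tau_j\le\sum_{U'}\tau'_j$. Since $y_j>0$ on $U$, Lemma~\ref{lem:weights}(ii) gives
\[
\sum_{j\in U}\varphi'(y_j)\le\sum_{j\in U}\varphi'(y'_j)+|V'\setminus V| .
\]
Add the symmetric inequality and substitute $\varphi'(y)=1-\gamma/(1+y)$.
\end{proof}

The next proof uses determinant-weighted subsets, as in volume sampling~\cite{DW}.

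\begin{lemma}\label{lem:cover}
For every rich $V$ there is a function $H\ge0$ with $\int H\le1$ such that, for all rich $V'$,
\[
\rho_{V'}\le\exp\bigl(O(\kappa)(1+s/\lambda)\bigr)\,H,\qquad\text{where } s=|V\triangle V'| .
\]
\end{lemma}
\begin{proof}
Consider the following experiment. Choose $T_0\subseteq V$ by including each element independently with probability $1/\lambda$. Choose a sequence $R$ over $\Gamma_k$ with probability $\frac12(2|\Gamma_k|)^{-|R|}$, and set $y_j=0$ for its entries. For each $j\in T_0\cup R$, independently, choose an integer $\xi_j$ with probability proportional to $(1+|\xi_j|)^{-2}$. Put
\[
\tilde A=\sum_{j\in T_0\cup R}e^{\xi_j-y_j}v_jv_j^T .
\]
Let $H(z)$ be the expected value of the density at $z$ of the centered Gaussian with covariance $\tilde A$. We count this density as $0$ if $\tilde A$ is singular.

Fix $V'$ and $z\in P(V')$, and set $y_j=0$ for $j\in V'\setminus V$. For $T\subseteq V'$ let $A_T=\sum_{j\in T}a'_ja_j'^{\,T}$. Let $\alpha(T)$ be the probability, given $T_0=T\cap V$, that $R$ lists $T\setminus V$ in a fixed order and that $\xi_j=\lceil y_j-y'_j\rceil$ for all $j\in T$. In that event $A_T\preceq\tilde A\preceq eA_T$. So, if $A_T$ is nonsingular, the Gaussian density at $z$ is at least
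\[
\phi(T)=(2\pi e)^{-k/2}(\det A_T)^{-1/2}\exp\bigl(-z^TA_T^{-1}z/2\bigr).
\]
Let $\pi$ be the distribution of a subset of $V'$ that includes each element independently with probability $1/\lambda$. For fixed $T\setminus V$, the events for different $T\cap V$ are disjoint. Summing over them, and then averaging over $T\setminus V$, we obtain
\begin{equation}\label{eq:H}
H(z)\ge(1-1/\lambda)^s\sum_{T:\,\det A_T>0}\pi(T)\alpha(T)\phi(T).
\end{equation}

A determinant is affine in the coefficient of each rank-one term, and $\E_\pi A_T=A'$. Hence $\E_\pi\det A_T=\det A'$, and $\tilde\pi(T)=\pi(T)\det A_T/\det A'$ is a probability distribution. The same fact, with Lemmas~\ref{lem:weights} and~\ref{lem:core}, yields the first two of the following estimates. The third follows from the first.
\begin{align*}
\Pr_{\tilde\pi}[j\in T]&\le\frac{\det(A'+a'_ja_j'^{\,T})}{\lambda\det A'}=\frac{1+\lambda\tau'_j}\lambda\le\frac3\lambda,\\
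\E_{\tilde\pi}\,z^TA_T^{-1}z&\le\frac{\E_\pi[\det(A_T+zz^T)-\det A_T]}{\det A'}=z^TA'^{-1}z\le2D,\\
\E_{\tilde\pi}\ln\frac{\det A_T}{\det A'}&\le\E_{\tilde\pi}\tr(A'^{-1}A_T)\le3\sum_j\tau'_j=3k .
\end{align*}
Write the sum in \eqref{eq:H} as an expectation under $\tilde\pi$ and apply Jensen's inequality. These estimates give
\begin{equation}\label{eq:H2}
\ln H(z)\ge-\tfrac12\ln\det A'-O(D+s/\lambda)+\E_{\tilde\pi}\ln\alpha(T).
\end{equation}

To bound the last term, use $\ln(1+|\xi|)=O(|\xi|^{1/3})$ and the first estimate:
\[
-\E_{\tilde\pi}\ln\alpha(T)\le\ln2+\frac{3\kappa s}\lambda+\frac{O(1)}\lambda\sum_{j\in V'}\bigl(1+|y_j-y'_j|^{1/3}\bigr).
\]
The sum in Lemma~\ref{lem:stable} remains $O(s)$ when it is extended to all $j\in V'$, since each added term is at most $1$. By Lemma~\ref{lem:weights}(i), both $\sum_{V'}(1+y_j)$ and $\sum_{V'}(1+y'_j)$ are $O(\lambda DL)$. H\"older's inequality with three equal exponents, followed by the AM--GM inequality, gives
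\[
\frac1\lambda\sum_{j\in V'}|y_j-y'_j|^{1/3}=O\bigl((s/\lambda)^{1/3}(DL)^{2/3}\bigr)=O(L^2s/\lambda+D).
\]
Since $L^2=O(D)$, $|V'|\le2\lambda D$ and $D\le\kappa$, inequality \eqref{eq:H2} becomes
\[
\ln H(z)\ge-\tfrac12\ln\det A'-O(\kappa)(1+s/\lambda).
\]
By Lemma~\ref{lem:core}, $\rho_{V'}(z)\le(2/\gamma)^k(\det A')^{-1/2}$, and the lemma follows.
\end{proof}

Let $V$ be rich, so that $\int g_V\ge\int\rho_V=1$. Suppose $\td_V(z)<t_1/2-\gamma\lambda$. If $z\in P(V')$ then $\td_{V'}(z)\ge t_1/2$, by Lemmas~\ref{lem:score} and~\ref{lem:core}, and so $|V\triangle V'|\ge\gamma\lambda$. By Lemma~\ref{lem:cover} and \eqref{eq:n},
\[
g_V(z)\le\max_{s\ge\gamma\lambda}\exp\bigl(-\eps s+O(\kappa)(1+s/\lambda)\bigr)H(z)\le\beta H(z).
\]
Thus the output has depth at least $t_1/2-\gamma\lambda=(1-O(\gamma))n/(2D)$ with probability at least $1-\beta$. Together with Theorem~\ref{thm:flat}, this proves Theorem~\ref{thm:main}(b). \qed

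\section{A matching lower bound}\label{sec:lower}

We return to affine coordinates. Let $\mathcal A$ be $\eps$-private, and suppose that on every input of size $n$ it returns a point of the affine hull with probability at least $1-\beta$. We use \emph{group privacy}: replacing $m$ elements changes the probability of any event by a factor of at most $e^{\eps m}$.

Assume first that $d\ge2$. Put $k=\lfloor d/2\rfloor+1\ge2$, $m=\lceil n/k\rceil$ and $\alpha=(X+1)^{k-1-d}$. Note that $\alpha\le(X+1)^{-d/2}\le1/2$. Draw $u_1,\ldots,u_k$ independently and uniformly from $G$, and let $S$ consist of $\lfloor n/k\rfloor$ or $m$ copies of each, $n$ in total.

An affine subspace of dimension $j$ projects injectively onto some $j$ coordinates, so it contains at most $(X+1)^j$ grid points. Hence the $u_i$ are affinely dependent with probability at most $\sum_{j=0}^{k-2}(X+1)^{j-d}\le\alpha$.

Let $U_i=\{u_j:j\ne i\}$, and let $E_i$ be the event that the output $x$ lies in $\aff(u_1,\ldots,u_k)$ but not in $\aff(U_i)$. If the $u_i$ are affinely independent and $x$ lies in their affine hull, then some barycentric coordinate of $x$ is nonzero, so some $E_i$ occurs. Thus, on input $S$,
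\[
\sum_i\Pr[E_i]\ge1-\beta-\alpha\ge2/5 .
\]

Let $S_i$ be obtained from $S$ by replacing the copies of $u_i$ by copies of another $u_j$. On input $S_i$, we have $x\notin\aff(U_i)$ with probability at most $\beta$, and $u_i$ is independent of the pair $(x,U_i)$. The event $E_i$ forces $u_i\in\aff(U_i\cup\{x\})$, a subspace of dimension at most $k-1$. So on input $S_i$ the event $E_i$ has probability at most $\beta\alpha$.

Group privacy, applied for each fixed choice of $u_1,\ldots,u_k$, now gives $2/5\le ke^{\eps m}\beta\alpha$. Since $k\le2\cdot2^{d/4}$, we obtain
\[
e^{\eps m}\ge\frac{(X+1)^{d/4}}{5\beta}.
\]
The right side is at least $2\sqrt2>e$, so $m\ge2$. Therefore $n>k$ and $m\le2n/k\le4n/d$. It follows that
\[
n\ge\frac d{4\eps}\Bigl(\frac d4\ln(X+1)+\ln\frac1{5\beta}\Bigr),
\]
which is the claimed bound, as $\beta\le1/10$.

For $d=1$ the usual packing argument suffices. On $n$ copies of a grid point, $\mathcal A$ returns each of the other $X$ grid points with probability at least $e^{-\eps n}(1-\beta)$. Hence $e^{\eps n}\ge X(1-\beta)/\beta$. This proves Theorem~\ref{thm:main}(c). \qed

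\section{Conclusions}

Under pure differential privacy, the sample complexity of finding a point in the convex hull is $\Theta\bigl((d^2\log(2X)+d\log(1/\beta))/\eps\bigr)$. It is attained in polynomial time whenever $X\ge d^{\Omega(1)}$.

We have not attained it in polynomial time on very coarse grids, such as the Boolean cube. There our efficient algorithm uses up to a factor $O(\log d)$ more points than necessary, and we do not know how to implement the mechanism of Section~\ref{sec:coarse} efficiently. We also leave open whether the depth can be raised from about $n/(2(d+1))$ to about $n/(d+1)$ with the same sample size and running time.

\end{document}
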